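# The Lucà–Rogers divergence exponent is sharp near full dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lucà and Rogers gave a necessary condition on the Sobolev regularity for Schrödinger solutions on $\mathbb R^n$ to converge to their data $\mathcal H^\alpha$-almost everywhere. We prove that their exponent is the exact threshold when $n-\frac1{n(n+3)}\le\alpha\le n$, for every $n\ge2$. We also improve the Du–Zhang sufficient condition for every $\frac{n+1}2\le\alpha<n$.

## 1. Results

Let $n\ge2$. Fix $\Psi\in C_c^1(\mathbb R^n)$ equal to $1$ near the origin. As in [LR], put
$$S_N(t)f(x)=(2\pi)^{-n/2}\int\Psi(\xi/N)\hat f(\xi)e^{i(x\cdot\xi-t|\xi|^2)}d\xi,\qquad u(x,t)=\lim_{N\to\infty}S_N(t)f(x).$$
Let $s_c(\alpha)$ be the infimum of the $s$ such that, for every $f\in H^s$, we have $u(x,t)\to u(x,0)$ as $t\downarrow0$ for $\mathcal H^\alpha$-a.e. $x$. Let
$$\alpha_n(s)=\sup_{f\in H^s}\dim\{x:\limsup_{t\downarrow0}|u(x,t)|=\infty\}.$$

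### Previous results

The value of $s_c(\alpha)$ was known for $\alpha\le n/2$ [BBCR] and for $\alpha=n$ [B, DGL, DZ]. Convergence at the endpoint for $\alpha=n$ is announced in [O].

The main theorem of Lucà and Rogers [LR] gives
$$s_c(\alpha)\ge\frac n{2(n+1)}+\frac{n-1}{2(n+1)}(n-\alpha)\tag{1.1}$$
for $\frac{3n+1}4\le\alpha\le n$, by examples with $\limsup|u|=\infty$. Lucà and Ponce-Vanegas [LP] extended (1.1) to $\alpha\ge n/2$. For $n\ge4$, Eceizabarrena and Ponce-Vanegas [EP] found stronger examples, which start to beat (1.1) at $\alpha=n-\frac1{n-1}$.

The best sufficient condition was that of Du and Zhang [DZ]:
$$s_c(\alpha)\le\frac{n(n+1-\alpha)}{2(n+1)},\qquad \frac{n+1}2\le\alpha\le n.\tag{1.2}$$
Kim's recent refinement [Ki] gives the same exponent for $\alpha$-dimensional weights. To my knowledge, $s_c(\alpha)$ was not known for any $n\ge2$ and $n/2<\alpha<n$. For recent progress on the wave equation, see [DHL].

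### New results

For $1\le\alpha<n$ put
$$\sigma=\min\Big\{n-\alpha,\ \frac{n+1-\alpha}{n^2+3n+1}\Big\}>0.$$

**Theorem 1.** Let $1\le\alpha<n$ and $f\in H^s(\mathbb R^n)$, where
$$s>\frac{n(n+1-\alpha)-\sigma}{2(n+1)}.$$
Then for $\mathcal H^\alpha$-a.e. $x$, $S_N(t)f(x)$ converges uniformly in $t\in[0,1]$. In particular $u(x,t)\to u(x,0)$ at those points.

This is strictly stronger than (1.2). Moreover $\sigma=n-\alpha$ exactly when $n-\alpha\le\frac1{n(n+3)}$, so in that range the inequality of [LR] becomes an equality.

**Corollary 2.** For every $n\ge2$,
$$s_c(\alpha)=\frac n{2(n+1)}+\frac{n-1}{2(n+1)}(n-\alpha)\qquad\text{if }\ n-\frac1{n(n+3)}\le\alpha\le n,$$
$$\alpha_n(s)=\frac{n^2-2(n+1)s}{n-1}\qquad\text{if }\ \frac n{2(n+1)}\le s\le\frac{n^2+2n-1}{2n(n+3)}.$$
For example, $\alpha_2(s)=4-6s$ for $\frac13\le s\le\frac7{20}$.

The lower bounds in the corollary are those of [LR], and the upper bounds are new. By [EP], an interval $[\alpha_0,n]$ on which (1.1) is sharp has length at most $\frac1{n-1}$ when $n\ge4$. We do not determine $s_c$ on the rest of $(n/2,n)$.

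Write $d=n+1$, $c=d-\alpha$, and
$$Ef(x,t)=\int_{[0,1)^n}e^{i(x\cdot\xi-t|\xi|^2/2)}f(\xi)\,d\xi .$$

**Theorem 3.** Let $1\le\alpha<n$. If a measure $\omega$ on $[0,R]^d$ satisfies $\omega(B_r)\le r^\alpha$ for all balls of radius $r\ge1$, then
$$\int|Ef|^2d\omega\lesssim_\varepsilon R^{\frac{\alpha-\sigma}{n+1}+\varepsilon}\|f\|_2^2 .$$

*Theorem 3 implies Theorem 1.* Let $m$ be a measure on a unit cube with $m(B_r)\le r^\alpha$, and let $t(x)\in[0,1]$ be measurable. Let $P_R$ be a smooth cutoff to $|\xi|\sim R$, and put
$$A_jf(x)=e^{it(x)\Delta}P_Rf(x)\,\mathbf 1_{\{j\le Rt(x)<j+1\}}.$$
Lifting a measure to a graph preserves the ball condition. Rescaling Theorem 3 therefore gives
$$\|A_j\|_{L^2\to L^2(m)}^2\lesssim R^{n-\alpha+\frac{\alpha-\sigma}{n+1}+\varepsilon}.$$
For $|j-j'|\ge C$, the kernel of $A_jA_{j'}^*$ is $O(R^{-10n})$ by non-stationary phase. Hence $\sum_jA_j$ obeys the same bound, and so does the maximal operator.

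Let $f_k$ be the dyadic pieces of $f$. For $k\ge1$ we have $\sup_N|S_Nf_k|\le\int_{N\sim2^k}|\partial_NS_Nf_k|\,dN$. It follows that $\sum_k\sup_{N,t}|S_N(t)f_k|\in L^2(m)$, which gives uniform convergence $m$-a.e. Frostman's lemma finishes the proof. ∎

### External inputs

We use two theorems. A *wave packet* $F_S$ has Fourier support in an $O(K^{-1})\times\dots\times O(K^{-1})\times O(K^{-2})$ plate of the paraboloid. It decays rapidly away from a dual tube $S$ of width $K$ and length $K^2$.

**Refined decoupling** ([GIOW, Theorem 4.2] for $k=n$; [DORZ, Theorem 1.2]; see also [Ki, Theorem 3.1]). *Let $1\le k\le n$ and $p=2(k+2)/k$. Suppose the frequencies of the $F_S$ lie within $O(K^{-1})$ of an affine $k$-plane in $\mathbb R^n$. Let $\Omega$ be a union of $K$-cubes in a ball of radius $O(K^2)$, each meeting at most $M$ of the dilates $K^\varepsilon S$. Then, up to rapidly decaying errors,*
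$$\Big\|\sum F_S\Big\|_{L^p(\Omega)}^p\lesssim_\varepsilon K^{O(\varepsilon)}M^{p/2-1}\sum\|F_S\|_p^p .$$

A $(\delta,\lambda,C)$-*set* is a $\delta$-separated set with at most a fraction $Cr^\lambda$ of its points in any ball of radius $r\ge\delta$.

**Furstenberg estimate** (Ren–Wang [RW, Theorem 4.1]). *Given $0<\lambda\le2$, $0<\gamma\le1$ and $\varepsilon>0$, there is $\varepsilon'>0$ such that the following holds for small $\delta$. Let $\mathcal P\subset[0,1]^2$ be a $(\delta,\lambda,\delta^{-\varepsilon'})$-set and $\mathcal T$ a family of dyadic $\delta$-tubes. Suppose each point of $\mathcal P$ lies in a $(\delta,\gamma,\delta^{-\varepsilon'})$-set of $\sim M$ tubes of $\mathcal T$. Then*
$$|\mathcal T|\gtrsim M\delta^{-\min\{\lambda,(\lambda+\gamma)/2,1\}+\varepsilon}.$$

### Method and credits

Section 3 turns a large solution into a random point $Z$ with a random velocity $\xi$. Decoupling gains if the velocities concentrate near low-dimensional planes. Sections 4 and 5 show that otherwise $Z$ is sparse in tubes, which is also a gain.

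The dichotomy descends from the Bourgain–Guth broad–narrow argument as used in [DZ]. The use of tube densities is as in [CIW]. The entropy bookkeeping is influenced by [HS] and by the phase-space branching functions of [CPZ]. Section 4 adapts arguments of Kaufman [Ka] and Falconer [F], and the radial projection bootstrap of Orponen, Shmerkin and Wang [OSW].

## 2. Entropy conventions

We work along a sequence $R\to\infty$ and pass to subsequences freely. Write $A\lessapprox B$ for $A\le R^{o(1)}B$, and $A\approx B$ if also $B\lessapprox A$. Random variables depend on $R$ and take at most $R^{O(1)}$ values.

We say that $U$ *determines* $V$ if $V$ takes $\lessapprox1$ values for each value of $U$. A *refinement* is conditioning on an event of probability $\gtrapprox1$.

Call $U$ *flat*, with entropy $H(U)$, if it takes $\lessapprox R^{H(U)}$ values, each with probability $\lessapprox R^{-H(U)}$. **Refinement preserves flatness and entropy.** The number $H(U)$ is the limit of the Shannon entropy divided by $\log R$. So conditional entropy and mutual information $I$, defined as usual, satisfy the Shannon inequalities.

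**(E1) Flattening.** Dyadic pigeonholing of probabilities gives a refinement making any one variable flat. Countably many variables are handled by treating the first $k(R)$ of them, with $k(R)\to\infty$ slowly. In our families $U_s$ with real parameters, $U_s$ leaves $\lessapprox R^{O(|s-s'|)}$ choices for $U_{s'}$, so rational parameters suffice. We therefore assume that all variables and finite tuples considered are flat.

**(E2) Freezing.** Outside an event of probability $o(1)$, the value of $W$ has probability $\approx R^{-H(W)}$. By Markov's inequality, we may also assume it is compatible with $\lessapprox R^{H(U|W)}$ values of $U$. Conditionally on such a *typical* value, $U$ is flat with entropy $H(U|W)$. Likewise, a bound $\mathbb E\,\Phi(W)\lessapprox R^{-b}$ with $\Phi\ge0$ gives $\Phi\lessapprox R^{-b}$ at typical values. Countably many such requirements can be imposed together.

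**(E3) Independence.** Suppose $I(U;V)=0$. After atypical values are discarded, the joint law is pointwise $\lessapprox$ the product law. The same holds for several variables whose entropies add. Moreover, for any function $\Phi$,
$$R^{-H(\Phi(U,V)|V)}\lessapprox\mathbb P\big(\Phi(U',V')=\Phi(U'',V')\big),\tag{2.1}$$
where $U',U'',V'$ are independent copies of $U,U,V$.

Indeed, put $p(\phi|v)=\mathbb P(\Phi(U',v)=\phi)$. The sum of $\mathbb P(v)p(\phi|v)$ over the $\lessapprox R^{H(\Phi,V)}$ values of $(\Phi,V)$ is $\gtrapprox1$. Cauchy–Schwarz gives (2.1).

**(E4) Concentration.** Fix vectors $e_1,\dots,e_{n^2}\in\mathbb R^n$, any $n$ of which are linearly independent. Let $\mathcal V_0$ be the family of all affine hyperplanes in $\mathbb R^n$, and $\mathcal V_i$ the family of those parallel to $e_i$. Put
$$\mathcal C_i(\xi,r\,|\,W)=\mathbb E\sup_{V\in\mathcal V_i}\mathbb P\big(\operatorname{dist}(\xi,V)\le r\,\big|\,W\big).$$
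This is the supremum of $\mathbb P(\operatorname{dist}(\xi,V(W))\le r)$ over $\mathcal V_i$-valued functions $V(\cdot)$. Hence it grows by at most a factor $R^{o(1)}$ under refinement, or when $W$ is replaced by a variable that $W$ determines.

**(E5) Diagonal sequences.** Given a sequence of such sequences, choose one term sufficiently far out in each. Along a subsequence, the resulting variables are flat and their entropies are the limits of the original entropies. Concentration bounds pass to the limit in the same way.

## 3. From a solution to a random point and velocity

Let $Z=(x,t)\in\mathbb Z^d\cap[0,R]^d$ and $\xi\in[0,1)^n$ be random. Put $\xi_\rho=R^{-\rho}\lfloor R^\rho\xi\rfloor$ and $t^{(r)}=\lfloor t/R^r\rfloor$. For $0\le w\le r\le1$ with $r-w\le\frac12$, put
$$T_{w,r}=\big(\xi_{r-w},\ \lfloor(x-t\xi_{r-w})/R^w\rfloor,\ t^{(r)}\big).$$
This records a direction, together with the tile of width $R^w$ and length $R^r$ in that direction which contains $Z$. We use two elementary facts throughout.

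- If $w\le w'$ and $r\le r'$, then $(T_{w,r},\xi_{r'-w'})$ determines $T_{w',r'}$.
- If $w\le r'\le r$, then $(T_{w,r},t^{(r')})$ and $(T_{w,r'},\xi_{r-w})$ determine each other.

Define the Lipschitz functions
$$h(w,r)=H(Z|T_{w,r}),\qquad D(\rho)=(n+2)\rho-h(\rho,2\rho),\qquad\mu(\rho)=H(\xi_\rho|Z).$$
Note that $D(0)=0$.

**Proposition 4.** Let $\|f\|_2=1$, $X\subset\mathbb Z^d\cap[0,R]^d$ and $A\ge R^{-O(1)}$. Suppose $\sup_{z+[0,1]^d}|Ef|\ge A$ for all $z\in X$, and $A^2|X|\approx R^\eta$. Then there are a random pair $(Z,\xi)$ with $Z\in X$ and nondecreasing Lipschitz functions $B_0,\dots,B_{n^2}$ on $[0,\frac12]$ such that
$$\mathcal C_i(\xi,R^{-\rho'}\,|\,T_{r-\rho,r})\lessapprox R^{B_i(\rho)-B_i(\rho')}\qquad(0\le\rho\le\rho'\le r/2\le1/2)\tag{3.1}$$
and, with $B_*(\rho)=\int_0^\rho\max_{i\ge1}B_i'$,
$$1-\eta\ge\int_0^{1/2}\max\Big\{\frac{2D'}{n+2},\ \frac{2D'}{n+1}-B_0',\ \frac{2D'}n-\frac{2d}nB_*',\ D'-\mu'\Big\}\,d\rho.\tag{3.2}$$

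The proof uses a selection lemma.

**Lemma 5.** Let $Y$ and $\mathbb S$ be finite sets with $|\mathbb S|\le R^{O(1)}$ and an incidence relation $y\sim S$. Let $c_{y,S}$ be numbers with $|\sum_{S\sim y}c_{y,S}|\ge1$ for all $y\in Y$. Let $\mathcal F_1,\dots,\mathcal F_q$, where $q=O(1)$, be families of subsets of $\mathbb S$, each covering $\mathbb S$.

Then there are $Y'\subset Y$ with $|Y'|\gtrapprox|Y|$, a set $\mathbb S'\subset\mathbb S$, and numbers $M,N_i$ such that, in $Y'\times\mathbb S'$:

1. every $y$ has degree $\approx M$ and satisfies $|\sum_{S\sim y}c_{y,S}|\gtrapprox1$;
2. $\mathbb S'$ is covered by $N_i$ members of $\mathcal F_i$;
3. each member of $\mathcal F_i$ carries $\lessapprox M|Y'|/N_i$ incidences.

*Proof.* Put $Q=\exp\sqrt{\log R}$. Let $M$ be the current maximal degree and $N_i$ the current minimal covering numbers.

For $i=1,\dots,q$ in turn, remove members of $\mathcal F_i$ that carry more than $QM|Y|/N_i$ of the remaining incidences, until there are none. The set $\mathbb S_i$ removed at stage $i$ is covered by fewer than $N_i/Q$ members. Let $\mathbb S_0$ be the remainder.

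One of $\mathbb S_0,\dots,\mathbb S_q$ contributes a fixed fraction of the sum on a fixed fraction of $Y$. Restrict to that set and those points. If the set is $\mathbb S_i$ with $i\ge1$, restart. If it is $\mathbb S_0$ and half the points have degree below $M/Q$, restart with those points. Otherwise keep the points of degree at least $M/Q$ and stop.

Each restart loses a constant factor and divides one of the positive integers $M,N_i$ by at least $Q$, without increasing the others. So there are $O(\sqrt{\log R})$ restarts, and the total loss is $R^{o(1)}$. ∎

*Proof of Proposition 4.* Fix a large integer $J$ and take an integer $K$ with $K^{2J}\sim R$. Start with $Z$ uniform on $X$. We construct successive truncations $\xi^j\in K^{-j}\mathbb Z^n$ of $\xi=\xi^J$, beginning with $\xi^0=0$.

Let $T_j$ be the tile of width $K^j$ and length $K^{2j}$ containing $Z$, in direction $\xi^j$. Let $W_j$ be the corresponding tile of width $K^{j+2}$ and length $K^{2j+2}$. Both variables also record $\xi^j$. We maintain the following property, with $A_0=A$.

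> For each value of $T_j$, the function $|E(f\mathbf 1_{\xi^j+[0,K^{-j})^n})|$ is at least $A_j\ge R^{-O(1)}$ somewhere in an $R^{o(1)}$-dilate of that tile.

**Step 1: the next digit.** Refine so that the values of $T_j$ have comparable probabilities, and fix a value of $W_j$. Parabolic rescaling turns it into a $K^2$-cube. The values of $T_j$ inside it become a set $Y$ of unit cubes. The function above becomes $|E\tilde f|$ with $\|\tilde f\|_1\le1$, and $|E\tilde f(z_y)|\ge A_j$ at a point $z_y$ within $R^{o(1)}$ of each $y\in Y$.

Write $E\tilde f=\sum F_S$ with $F_S=\phi_S\,E(\tilde f\mathbf 1_\theta)$. Here $\theta$ runs over $K^{-1}$-cubes and $S$ over the dual tiles. For each $\theta$, the $\phi_S$ form a partition of unity by affine copies of a Schwartz function with compactly supported Fourier transform.

Declare $y\sim S$ if $y$ meets $LS$. We choose $L=R^{o(1)}$ large enough to dominate the earlier dilations and the one in refined decoupling, and to make the other packets negligible near $z_y$.

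Pigeonhole so that the packets with $\|F_S\|_\infty\sim A'$ contribute $\gtrapprox A_j$ at $\gtrapprox|Y|$ of the points $z_y$. Apply Lemma 5 to these packets, using the family of singletons and, for $0\le i\le n^2$, the family of sets
$$\{S:\operatorname{dist}(\theta_S,V)\le C/K\},\qquad V\in\mathcal V_i,\quad C=1+\sqrt n.$$
Call the output $Y,\mathbb S,M,N_{i,j}$. Note that $N_{i,j}\lesssim K$.

Refine so that $T_j$ lies in the selected set $Y$, and so that $A',|Y|,|\mathbb S|,M,N_{i,j}$ are the same, up to factors of $2$, for all values of $W_j$. Given $(Z,\xi^j)$, choose $S\in\mathbb S$ uniformly among the packets incident to $T_j$. Its cube $\theta_S$ defines $\xi^{j+1}$. The inductive property holds with $A_{j+1}\sim A'$.

Given $W_j$, the pair $(T_j,S)$ is uniform on the incidences up to factors $R^{o(1)}$. Property 3 therefore gives
$$\mathcal C_i(\xi^{j+1},CK^{-j-1}\,|\,W_j)\lessapprox1/N_{i,j}.\tag{3.3}$$
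Property 3 for singletons shows that $(W_j,S)$ is flat. This pair and $T_{j+1}$ determine each other. Writing $D_j$ and $\mu_j$ for the values of $D$ and $\mu$ at $j/(2J)$, we get
$$R^{H(T_{j+1})-H(T_j)}\approx\frac{|\mathbb S|}{|Y|},\qquad R^{\mu_{j+1}-\mu_j}\approx M,\qquad R^{D_{j+1}-D_j}\approx\Gamma:=\frac{|\mathbb S|K^{n+2}}{M|Y|}.$$
These relations and (3.3) survive all later refinements.

**Step 2: decoupling.** Suppose $\mathbb S$ is partitioned into $N$ classes $\mathbb S_V$, each with frequencies within $O(1/K)$ of a $k$-plane. We claim that
$$A_j^2\lessapprox NMA'^2\,\Gamma^{k/(k+2)}.\tag{3.4}$$

First let $k\ge1$ and $p=2(k+2)/k$. Put $G_V=\sum_{\mathbb S_V}F_S$, and let $M_V(y)$ be the degree of $y$ in $\mathbb S_V$. We omit the negligible terms with $M_V(y)=0$. Apply local constancy at unit scale and refined decoupling for each dyadic size of $M_V$. This gives
$$\sum_y|G_V(z_y)|^pM_V(y)^{1-p/2}\lessapprox A'^p|\mathbb S_V|K^{n+2}.$$
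Since $\sum_VM_V(y)\approx M$, Hölder's inequality gives
$$A_j^p\lessapprox N^{p/2}M^{p/2-1}\sum_V|G_V(z_y)|^pM_V(y)^{1-p/2}.$$
Summing over $y$ proves (3.4).

For $k=0$, (3.4) follows from the trivial bound $A_j\lessapprox MA'$ and from $M\lessapprox N$.

We may take $N=1$ for $k=n$, and $N=N_{0,j}$ for $k=n-1$. For $k=n-2$, use the covers belonging to the $n$ smallest of the numbers $N_{i,j}$, $i\ge1$. Each frequency lies near one hyperplane from each of these covers. The corresponding $e_i$ form a basis, so two of those hyperplanes meet at an angle $\gtrsim1$. Hence $N$ can be taken comparable to the square of the $n$th smallest $N_{i,j}$, and so
$$N\lesssim\prod_{i\ge1}N_{i,j}^{2/(n^2-n+1)}.$$

Put $\mathcal E_j=A_j^2R^{H(T_j)}K^{j(n+2)}$. Then $\mathcal E_{j+1}/\mathcal E_j\approx A'^2M\Gamma/A_j^2$. By (3.4) and the trivial bound,
$$\mathcal E_{j+1}/\mathcal E_j\gtrapprox N^{-1}\Gamma^{2/(k+2)}\quad(k=n,n-1,n-2),\qquad\mathcal E_{j+1}/\mathcal E_j\gtrapprox\Gamma/M.\tag{3.5}$$
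Also $\mathcal E_0\approx R^\eta$. Local constancy on the tiles $T_J$, followed by Plancherel's theorem for times $|t|\lessapprox R$, gives $\mathcal E_J\lessapprox R$.

**Step 3: several digits.** Let $B_i$ be piecewise linear, with increment $\lim\log_RN_{i,j}$ on $[\frac j{2J},\frac{j+1}{2J}]$. Take grid values $\rho=\frac{j_0}{2J}<\rho'=\frac{j_1}{2J}$ and $r\ge2\rho'$, and put $U=T_{r-\rho,r}$.

For $j_0\le j<j_1$, the variable $W_j$ determines $(U,\xi^j)$. Apply (3.3), (E4) and Markov's inequality. On an event $G$ of probability $1-o(1)$ we obtain
$$\sup_{V\in\mathcal V_i}\mathbb P\big(\operatorname{dist}(\xi^{j+1},V)\le CK^{-j-1}\,\big|\,U,\xi^j\big)\lessapprox1/N_{i,j}$$
for all of the finitely many choices of parameters.

If $\xi$ is within $K^{-j_1}$ of $V(U)$, then each $\xi^{j+1}$ is within $CK^{-j-1}$ of it. By successive conditioning, this happens together with $G$ with probability $\lessapprox\prod_{j_0\le j<j_1}N_{i,j}^{-1}$. Refining to $G$ proves (3.1) at grid values.

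**Step 4: the limit $J\to\infty$.** The functions $D,\mu,B_i$ are Lipschitz uniformly in $J$. Pass to uniform limits and to a diagonal sequence. Rounding parameters to the grid costs $R^{O(1/J)}$, so (3.1) holds.

Partition $[0,\frac12]$ into intervals and use one of the four bounds (3.5) on each. Taking the supremum over all such choices gives (3.2), because $\frac{2n^2}{n^2-n+1}\le\frac{2d}n$. ∎

## 4. Local inequalities

In this section the large parameter is $\delta^{-1}$. Let $z=(x,t)\in[0,1]^d$ and $v\in[0,1]^n$ be random points of the $\delta$-grids, and let $y$ be $x-tv$ rounded to accuracy $\delta$. A subscript $s\in[0,1]$ denotes rounding to accuracy $\delta^s$.

Call $v$ *$(\mathcal V_i,\beta)$-spread* if
$$\sup_{V\in\mathcal V_i}\mathbb P(\operatorname{dist}(v,V)\le\delta^s)\lessapprox\delta^{\beta s}\qquad(0\le s\le1).$$
By monotonicity, such bounds are uniform in $s$.

**Lemma 6.** If $H(t_s|y,v)>0$ for every $s>0$, then $H(z)\ge H(v|z)$.

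*Proof.* The times compatible with a typical value of $(y,v)$ do not fit in an interval of length $2\delta^s$. So, for typical $(z,v)$, there is a second value $z'$ of $z$ with $|t-t'|\ge\delta^s$ that lies within $O(\delta)$ of the line through $z$ with velocity $v$.

The pair $(z,z')$ leaves $O(\delta^{-ns})$ choices for $v$. Hence $H(z,v)\le2H(z)+ns$. Let $s\to0$. ∎

Lemmas 7 and 9 assume that
$$I(z;v)=0,\qquad H(t_s|y,v)\ge ls\quad(0\le s\le1).\tag{4.1}$$

**Lemma 7.** Assume (4.1). If $v$ is $(\mathcal V_i,\beta)$-spread for some $i\ge1$ and $l+\beta>1$, then $H(y|v)\ge n-1$.

*Proof.* Let $x',y'$ be the projections of $x,y$ to $e_i^\perp\cong\mathbb R^{n-1}$, and let $m$ be the law of $z'=(x',t)$. Put
$$P(s)=ns-H(z'_s),\qquad G(s)=(n-1)s-H(y'_s|v).$$
The function $G$ is nondecreasing and $G(0)=0$. Since $H(z'_s)\ge H(z'_s|v)\ge H(y'_s|v)+ls$, we have $P(s)\le G(s)+(1-l)s$.

By (2.1) and Fourier inversion,
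$$\delta^{-G(1)}\lessapprox\mathbb E_v\int_{\zeta\in e_i^\perp,\ |\zeta|\le1/\delta}|\hat m(\zeta,-\zeta\cdot v)|^2d\zeta .$$
As $m$ has bounded support, the integrand is at most
$$C_N\int|\hat m(\zeta,\tau)|^2(1+|\tau+\zeta\cdot v|)^{-N}d\tau .$$
The regions $|\zeta|\le1$ and $|\tau|\gg|\zeta|$ contribute $O(1)$. For $|\zeta|\sim\delta^{-s}$, spreading bounds the expectation of the weight by $\delta^{\beta s-o(1)}$. By Plancherel's theorem, the integral of $|\hat m|^2$ over $B(0,C\delta^{-s})$ is $\lessapprox\delta^{-P(s)}$. Thus
$$G(1)\le\max_s\,[P(s)-\beta s]\le\max_s\,[G(s)-(l+\beta-1)s].$$
For $s>0$ the last expression is smaller than $G(1)$. So the maximum is attained at $s=0$, and $G(1)=0$. ∎

**Lemma 8.** Let $P$ be a random point in a bounded part of a plane, or in a projective plane. Let $\mathcal L$ be a random line through $P$, and let $W$ be any variable. Let $0<\lambda\le2$ and $0<\gamma\le1$. If $H(P_s|W)\ge\lambda s$ and $H(\mathcal L_s|P,W)\ge\gamma s$ for all $s$, then
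$$I(P_s;\mathcal L_s|W)\ge s\min\{\lambda,(\lambda+\gamma)/2,1\}.$$

*Proof.* Freeze $W$ and refine to one bounded chart for points and lines. The typical values of $P_s$ form a $(\delta^s,\lambda,\delta^{-o(1)})$-set. For each of them, the conditionally typical values of $\mathcal L_s$ form a $(\delta^s,\gamma,\delta^{-o(1)})$-set of size $\approx\delta^{-H(\mathcal L_s|P_s,W)}$. There are $\lessapprox\delta^{-H(\mathcal L_s|W)}$ tubes in all. Pigeonhole the sizes and apply the Furstenberg estimate. ∎

**Lemma 9.** Assume (4.1) with $l>0$. Suppose $H(v_s)\ge\beta s$ for all $s$, where $0<\beta\le1$. Suppose also that $v$ is $(\mathcal V_0,\beta_0)$-spread for some $\beta_0>0$. Then
$$H(z)\ge(d-\beta)l+\beta.$$

*Proof.* Discard the atypical values of $z$. Let $\mathbf v=(v^1,\dots,v^n)$ be copies of $v$ that are conditionally independent given $z$. Let $g^1,\dots,g^{n-1}$ be independent uniform points of the $\delta$-grid in $[0,1]^n$.

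The atoms of $(z,\mathbf v)$ have probability $\lessapprox\delta^{H(z)+nH(v)}$. So the entropies of $z$, the $v^i$ and the $g^j$ add, and (E3) applies.

Write $\bar v=(v,1)\in\mathbb R^d$. By spreading, any one of the vectors $\bar v^i,\bar g^j$ lies within $\delta^s$ of the span of at most $n$ others with probability $\lessapprox\delta^{\beta_0s}$. Letting $s\to0$ slowly, we may assume that any collection of at most $d$ of these vectors has wedge product $\gtrapprox1$.

**Step 1: radial projections.** For $0\le k\le n-1$ put
$$W_k=(v^1,\dots,v^k,g^{k+1},\dots,g^{n-1}).$$
For $i>k$, let $\Pi^{k,i}$ be the hyperplane of $\mathbb R^d$ spanned by the lifts of $W_k$ and by $\bar v^i$. We claim that
$$H(\Pi_s^{k,i}|W_k)\ge\beta s.\tag{4.2}$$

Let $k=0$, and let $v',v''$ be independent copies of $v$. A collision in (2.1) forces
$$|\det(\bar v',\bar v'',\bar g^1,\dots,\bar g^{n-1})|\lesssim\delta^s.$$
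This determinant is comparable to $|v'-v''|$ times the successive distances of the $\bar g^j$ from the preceding spans. Each such distance is at most $r$ with conditional probability $O(r+\delta)$. So the collision probability is
$$\lessapprox\mathbb E\min\{1,\delta^s/|v'-v''|\}\lessapprox\delta^{\beta s}.$$

Now let $k\ge1$ and assume (4.2) for $k-1$. Let $W$ be $W_k$ with $v^k$ removed. The quotient of $\mathbb R^d$ by the span of its lifts is three-dimensional. Let $P,P'$ be the images of $\bar v^k,\bar v^i$ in the associated projective plane. Since $W_{k-1}=(W,g^k)$, the inductive hypothesis gives
$$H(P_s|W)\ge\beta s,\qquad H(P'_s|W)\ge\beta s.$$
The line $\mathcal L=PP'$ corresponds to $\Pi^{k,i}$. Put
$$m(s)=H(\mathcal L_s|W,v^k),\qquad m'(s)=H(\mathcal L_s|W,v^i),\qquad\gamma=\inf_{s>0}\frac{\min\{m(s),m'(s)\}}s.$$
Spreading and (2.1) give $\gamma\ge\beta_0$, and clearly $\gamma\le1$. Independence gives
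$$I(P_s;\mathcal L_s|W)\le I(v^k;\mathcal L_s|W,v^i)\le m'(s),$$
and symmetrically $I(P'_s;\mathcal L_s|W)\le m(s)$. By Lemma 8, $\gamma\ge\min\{\beta,(\beta+\gamma)/2\}$. Thus $\gamma\ge\beta$, which proves (4.2).

**Step 2: successive projections.** Let $z^k$ be the projection of $z$ to $\{\bar v^1,\dots,\bar v^k\}^\perp$, with $z^0=z$. Let $y^k$ be $x-tv^k$ rounded to accuracy $\delta$.

The pair $(y^k,\mathbf v)$ determines $z^k_s$. Given this pair, $z_s^{k-1}$ determines $t_s$ by transversality. Hence
$$H(z^{k-1}_s|z^k_s,\mathbf v)\ge H(t_s|y^k,\mathbf v)=H(t_s|y^k,v^k)\ge ls.\tag{4.3}$$

Take $W=W_{n-1}$ and $P=z^{n-1}$, a point in a plane. Let $\mathcal L$ be the line through $P$ parallel to the projection of $\bar v^n$. By (4.3), $H(P_s|\mathcal L_s,W)\ge ls$. By (4.2) and independence from $z$, $H(\mathcal L_s|P,W)\ge\beta s$.

Put $\lambda=\inf_{s>0}H(P_s|W)/s$, so that $l\le\lambda\le2$. Lemma 8 gives
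$$\lambda\ge l+\min\{\lambda,(\lambda+\beta)/2,1\}.$$
Since $l>0$, this implies $\lambda\ge\min\{2l+\beta,\,l+1\}\ge2l+\beta(1-l)$. Finally, (4.3) and the chain rule give $H(z)\ge(n-1)l+\lambda$. ∎

## 5. Spread velocities force sparse tubes

Return to the pair $(Z,\xi)$ of Proposition 4. Define
$$\psi(\rho)=\min_{\rho\le w\le1-\rho}\big[\alpha w+\rho-h(w,w+\rho)\big],\qquad\Theta(\rho)=\int_0^\rho\min\Big\{\mu',\frac{nd}2B_0'\Big\}.$$
Taking $w=\rho$ shows that
$$D(\rho)\ge c\rho+\psi(\rho).\tag{5.1}$$

**Proposition 10.** Let $0\le\rho_-<\rho_+\le\frac12$ and $\Lambda=\rho_+-\rho_-$.

1. Always $\psi(\rho_+)\ge\psi(\rho_-)$.
2. If $B_*(\rho_-+a)-B_*(\rho_-)\ge\sigma a$ for $0\le a\le\Lambda$, then $\psi(\rho_+)\ge\psi(\rho_-)+\sigma\Lambda$.
3. If $0<\beta\le1$ and $\Theta(\rho_-+a)-\Theta(\rho_-)\ge\beta a$ for $0\le a\le\Lambda$, then $\psi(\rho_+)\ge\psi(\rho_-)+\frac c{d-\beta}\Lambda$.

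*Proof.* Let $w_0$ attain the minimum defining $\psi(\rho_+)$, and put $r_0=w_0+\rho_+$. For $0\le b\le a\le\Lambda$ put
$$S(a,b)=T_{w_0+\Lambda-a,\ r_0-b},\qquad\ell(b)=H\big(t^{(r_0-b)}\,\big|\,S(\Lambda,0)\big),\qquad\nu(a)=H(S(a,a)).$$
The tile $S(a,b)$ has direction $\xi_{\rho_-+a-b}$. The functions $\ell$ and $\nu$ are nondecreasing and Lipschitz, and $\ell(0)=0$.

Put $\Delta=\Lambda+\psi(\rho_-)-\psi(\rho_+)$. We have
$$h(w_0,r_0)\le\ell(\Lambda)+H(Z|S(\Lambda,\Lambda)),\qquad H(Z|S(a,a))=H(Z,\xi_{\rho_-})-\nu(a).$$
For any $a_0\in[0,\Lambda]$, bound $H(Z|S(a_0,a_0))$ using the definition of $\psi(\rho_-)$. This gives
$$\Delta\le\ell(\Lambda)+\alpha(\Lambda-a_0)-\big(\nu(\Lambda)-\nu(a_0)\big).\tag{5.2}$$
Taking $a_0=\Lambda$ gives $\Delta\le\ell(\Lambda)\le\Lambda$, which is part 1.

**Magnification.** Let $a+\varepsilon\le\Lambda$ and $\rho=\rho_-+a-b$. Freeze a typical value of $S(a,b)$. Rescale its tile to $[0,1]^d$ and its velocity cube to $[0,1]^n$, and round at $\delta=R^{-\varepsilon}$. This produces a pair $(z,v)$ as in Section 4. With the left sides normalised by $\log\delta^{-1}$,
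$$\begin{aligned}
\varepsilon H(z)&=H\big(S(a+\varepsilon,b+\varepsilon)\,|\,S(a,b)\big),\\
\varepsilon H(y|v)&=H\big(S(a+\varepsilon,b)\,|\,S(a,b),\xi_{\rho+\varepsilon}\big),\\
\varepsilon I(z;v)&=H\big(\xi_{\rho+\varepsilon}|S(a,b)\big)-H\big(\xi_{\rho+\varepsilon}|S(a+\varepsilon,b+\varepsilon)\big),\\
\varepsilon H(t_s|y,v)&\ge\ell(b+s\varepsilon)-\ell(b),\\
\varepsilon H(v_s|z)&\ge\mu(\rho+s\varepsilon)-\mu(\rho).
\end{aligned}\tag{5.3}$$
The fourth line holds because $(S(\Lambda,0),t^{(r_0-b)})$ determines $S(a+\varepsilon,b)$. The fifth holds because $(Z,\xi_\rho)$ determines $S(a+\varepsilon,b+\varepsilon)$.

Since $2(\rho+\varepsilon)\le2\rho_+-2b\le r_0-b$, the bound (3.1) applies and gives
$$\sup_{V\in\mathcal V_i}\mathbb P(\operatorname{dist}(v,V)\le\delta^s)\lessapprox\delta^{(B_i(\rho+s\varepsilon)-B_i(\rho))/\varepsilon}.\tag{5.4}$$

Given $a_0<\Lambda$, we use the grids $a_0+\varepsilon\mathbb Z$, where $\varepsilon=(\Lambda-a_0)/N$ and $N$ runs over the powers of $2$. To each $(a,b)$ associate the magnification at the grid point obtained by rounding down.

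The third line of (5.3) telescopes along each diagonal of the grid, so the values of $I(z;v)$ on a diagonal sum to at most $n$. Thus $I(z;v)$ has integral $O(\varepsilon)$, both over the triangle $a_0\le b\le a<\Lambda$ and over its diagonal $a=b$. These bounds are summable over the grids. Consequently
$$I(z;v)\to0\quad\text{for a.e. }(a,b),\text{ and for a.e. point of the diagonal.}\tag{5.5}$$

**Proof of part 2.** Let $a_0$ be the last minimiser of $\ell(a)-(1-\sigma)a$ on $[0,\Lambda]$. Then $\ell(a_0)\le(1-\sigma)a_0$. It suffices to prove
$$\nu(\Lambda)-\nu(a_0)\ge\ell(\Lambda)-\ell(a_0)+(n-1)(\Lambda-a_0).\tag{5.6}$$
Indeed, (5.2) and $\alpha-n+1\le1-\sigma$ then give $\Delta\le(1-\sigma)\Lambda$.

Assume $a_0<\Lambda$ and write $S_{i,j}=S(a_0+i\varepsilon,a_0+j\varepsilon)$. Put
$$\begin{aligned}
\ell_{i,j}&=H\big(t^{(r_0-a_0-(j+1)\varepsilon)}\,|\,S_{i,j}\big)&&(0\le j<i\le N),\\
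\nu_{i,j}&=H(S_{i+1,j+1}\,|\,S_{i,j})&&(0\le j\le i<N),\\
q_{i,j}&=H\big(S_{i+1,j}\,|\,S_{i,j},\ \xi_{\rho_-+(i-j+1)\varepsilon}\big)&&(0\le j\le i<N).
\end{aligned}$$
Use the chain rule, revealing position before time in the first relation below and time before position in the second. By the two facts at the start of Section 3,
$$q_{i,j}+\ell_{i+1,j}\le\nu_{i,j}\quad(j\le i),\qquad\nu_{i,j}=\ell_{i,j}+q_{i,j+1}\quad(j<i).$$
Hence $q_{i,j}\le q_{i,j+1}+(\ell_{i,j}-\ell_{i+1,j})$ for $j<i$. The bracket is nonnegative, since $S_{i+1,j}$ determines $S_{i,j}$. Also $q_{i,i}\le\nu_{i,i}-\ell_{i+1,i}$. With $L_i=\sum_{j<i}\ell_{i,j}$, we obtain
$$\max_jq_{i,j}\le\nu_{i,i}+L_i-L_{i+1}.$$
Now $L_0=0$, and $L_N\ge\ell(\Lambda)-\ell(a_0)$ by the fourth line of (5.3). Summing over $i$ gives
$$\sum_{i<N}\max_jq_{i,j}\le\nu(\Lambda)-\nu(a_0)-\big(\ell(\Lambda)-\ell(a_0)\big).\tag{5.7}$$

For every $a>a_0$, the hypothesis and the choice of $a_0$ give
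$$\int_{a_0}^a\big[\ell'(b)+B_*'(\rho_-+a-b)\big]\,db>a-a_0 .$$
By Fubini's theorem, for a.e. $a$ there are $b\in(a_0,a)$ and $k\ge1$ such that (5.5) holds at $(a,b)$, the derivatives below exist, and
$$\ell'(b)+B_k'(\rho_-+a-b)>1.$$
Take a diagonal sequence of the associated magnifications, along any subsequence of $\varepsilon\to0$. By (5.3), (5.4) and differentiability, it satisfies Lemma 7 with $l=\ell'(b)$ and $\beta=B_k'(\rho_-+a-b)$.

Therefore $\liminf_{\varepsilon\to0}\varepsilon^{-1}\max_jq_{i,j}\ge n-1$ for a.e. $a$, where $i=\lfloor(a-a_0)/\varepsilon\rfloor$. Fatou's lemma and (5.7) give (5.6).

**Proof of part 3.** If $\ell(\Lambda)=0$, then $\Delta\le0$, which suffices. Otherwise let $\mathcal A=\{a:\ell'(a)>0\}$ and $a_0=\inf\mathcal A$.

At a.e. $a\in\mathcal A$, take a diagonal sequence of the magnifications associated with $(a,a)$. These all have $\rho=\rho_-$. By (5.3)–(5.5) and the hypothesis on $\Theta$, Lemma 9 applies with $l=\ell'(a)$ and $\beta_0=\frac{2\beta}{nd}$. Thus
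$$\nu'\ge(d-\beta)\ell'+\beta\quad\text{a.e. on }\mathcal A.$$

Next let $b\in\mathcal A$ and $b<a\le\Lambda$. Apply Lemma 6 to the magnification at $(b,b)$ with $\varepsilon=a-b$. It gives
$$\nu(a)-\nu(b)\ge\mu(\rho_-+a-b)-\mu(\rho_-)\ge\beta(a-b).$$
By continuity this holds for all $b\in\overline{\mathcal A}$. Hence $\nu'\ge\beta$ a.e. on $\overline{\mathcal A}$, and $\nu$ has average slope at least $\beta$ on each component of $[a_0,\Lambda]\setminus\overline{\mathcal A}$. Altogether,
$$\nu(\Lambda)-\nu(a_0)\ge(d-\beta)\ell(\Lambda)+\beta(\Lambda-a_0).$$
Since $\alpha\ge\beta$, (5.2) gives $\Delta\le(\alpha-\beta)\Lambda-(d-\beta-1)\ell(\Lambda)$. Together with $\Delta\le\ell(\Lambda)$, this yields
$$\Delta\le\frac{\alpha-\beta}{d-\beta}\Lambda=\Big(1-\frac c{d-\beta}\Big)\Lambda.\qquad∎$$

## 6. Proof of Theorem 3

Suppose the theorem fails along a sequence $R\to\infty$, with $\|f\|_2=1$. Pigeonhole the unit cubes according to their $\omega$-mass and to the supremum of $|Ef|$ on them. We obtain $X,A,\eta$ as in Proposition 4, and $\chi\ge0$, such that the selected cubes have mass $\approx R^{-\chi}$ and
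$$\int|Ef|^2d\omega\lessapprox R^{\eta-\chi}.$$
The ball condition gives $h(w,w)\le\alpha w+\chi$, so $\psi(0)\ge-\chi$. As $\frac{\alpha-\sigma}d=1-\frac{c+\sigma}d$, we reach a contradiction once we prove
$$1-\eta+\chi\ge\frac{c+\sigma}d.\tag{6.1}$$

**The parameters.** Put $\kappa=(n^2+3n+1)^{-1}$ and $\theta=\sigma/c\le\kappa$. Define
$$\beta_*=\frac{d(d+1)\theta}{1+(d+1)\theta}\le\frac{n+2}{n+3},\qquad\text{so that}\qquad\frac c{d-\beta_*}=\sigma+\frac{c+\sigma}d.\tag{6.2}$$
We claim that
$$\frac c{d-\beta}-\frac\beta n\ge\sigma\qquad(0\le\beta\le\beta_*).\tag{6.3}$$
The left side is nonincreasing in $\beta$, since $c\le n\le d-\beta$. By (6.2), it is enough to check that $\beta_*\le\frac nd(c+\sigma)$.

Since $\sigma\le c-1$, we have $c+\sigma\ge\frac{1+\theta}{1-\theta}$. The required inequality then follows from the identity
$$n(1+\theta)\big(1+(d+1)\theta\big)-d^2(d+1)\theta(1-\theta)=(1-\theta/\kappa)\big(n-(n+2)\theta\big)\ge0.$$

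**The scales.** Fix a large $N$ and put $\beta_k=k\beta_*/N$. Let $\rho_0$ minimise $B_*(\rho)-\sigma\rho$ on $[0,\frac12]$. For $1\le k\le N$, let $\rho_k$ minimise $\Theta(\rho)-\beta_k\rho$ on $[\rho_{k-1},\frac12]$. Put $\rho_{N+1}=\frac12$. Then
$$B_*(\rho_0)\le\sigma\rho_0,\qquad\Theta(\rho_k)-\Theta(\rho_{k-1})\le\beta_k(\rho_k-\rho_{k-1})\quad(1\le k\le N).$$

By minimality, part 2 of Proposition 10 applies starting from $\rho_0$, and part 3 applies starting from $\rho_k$ with $\beta=\beta_k$. By (5.1), we get $D\ge\underline D-\chi$. Here $\underline D$ is the continuous piecewise linear function with $\underline D(0)=0$ and the slopes in the table below.

**Summation.** In (3.2), use the third expression on $[0,\rho_0]$ and the first on $[\rho_N,\frac12]$. Averaging the first and fourth expressions, with weights $1-\frac2{nd}$ and $\frac2{nd}$, gives $\frac2dD'-\frac2{nd}\mu'$. Together with the second expression, this shows that the integrand is at least $\frac2dD'-\frac2{nd}\Theta'$. We use that bound on $[\rho_0,\rho_N]$. Therefore
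$$\begin{aligned}1-\eta\ge{}&\Big(\frac2n-\frac2d\Big)D(\rho_0)+\Big(\frac2d-\frac2{d+1}\Big)D(\rho_N)+\frac2{d+1}D\big(\tfrac12\big)\\&-\frac{2d}n\sigma\rho_0-\frac2{nd}\sum_{k=1}^N\beta_k(\rho_k-\rho_{k-1}).\end{aligned}$$
The coefficients of $D$ are positive and sum to $2/n\le1$. So we may replace $D$ by $\underline D$ at a cost of at most $\chi$. Thus $1-\eta+\chi$ is at least the integral over $[0,\frac12]$ of the rate in the last column.

| Interval | Slope of $\underline D$ | Rate |
|---|---|---|
| $[0,\rho_0]$ | $c$ | $\frac2n(c-d\sigma)$ |
| $[\rho_0,\rho_1]$ | $c+\sigma$ | $\frac2d\big(c+\sigma-\frac{\beta_1}n\big)$ |
| $[\rho_k,\rho_{k+1}]$, $1\le k<N$ | $c+\frac c{d-\beta_k}$ | $\frac2d\big(c+\frac c{d-\beta_k}-\frac{\beta_{k+1}}n\big)$ |
| $[\rho_N,\frac12]$ | $c+\frac c{d-\beta_*}$ | $\frac2{d+1}\big(c+\frac c{d-\beta_*}\big)$ |

Every rate is at least $\frac2d(c+\sigma)-O(1/N)$. For the first row this follows from $c\ge(d^2+n)\sigma=\sigma/\kappa$. The second row is immediate, the third follows from (6.3), and the fourth from (6.2).

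Letting $N\to\infty$ proves (6.1). This proves Theorem 3, and with it Theorem 1 and Corollary 2. ∎
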